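\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{A sharp Freiman--Ruzsa theorem for function fields,\\ uniform in the field of constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A\subset\F_q[t]$ satisfy $|A+\lambda A|\leq K_1|A|$ for all $\lambda\in\F_q$ and $|A+tA|\leq K_2|A|$. We show that, for every $q$, the set $A$ is covered by $K_1^{409}$ translates of a progression of rank at most $\lceil\log_qK_2\rceil$ and size at most $K_1^{409}|A|$. For $q=p$ prime, assuming the first condition only for $\lambda=1$, we obtain rank at most $\log_pK_2$ and exponent $O(\log\min(p,K_2))$, and both are best possible. These results sharpen an inverse theorem of Bloom. We also prove Bloom's conjecture on sums of transcendental dilates of sets of real numbers.
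\end{abstract}

In the ring $\F_q[t]$ the counterpart of a set of integers with small doubling is a set $A$ for which $A+tA$ is not much larger than $A$. Bloom \cite{Bl} showed that such sets are described, with polynomial losses, by generalised progressions. We write $[n]$ for the set of polynomials of degree less than $n$ and $\langle A\rangle$ for the $\F_q$-span of $A$.

\begin{definition}
A \emph{progression of rank at most $r$} is a set $P=x_0+[n_1]\cdot x_1+\cdots+[n_r]\cdot x_r$ with $x_i\in\F_q[t]$. (When $r=0$ this is a point.) It is \emph{$L$-close} to $A$ if $L^{-1}|A|\leq|P|\leq L|A|$ and there are sets $S\subset\F_q[t]$ and $S'\subseteq P$, each of size at most $L$, such that
\[A\subseteq P+S\quad\text{and}\quad P\subseteq A-A+S'.\]
\end{definition}

Suppose that $|A+\lambda A|\leq K_1|A|$ for all $\lambda\in\F_q$ and $|A+tA|\leq K_2|A|$, where $K_1,K_2\geq2$. Bloom's theorem gives a progression of rank $O_q(\log K_1K_2)$ which is $(K_1K_2)^{O_q(1)}$-close to $A$, with $|P|/|A|$ and $|S'|$ at most $K_1^{O_q(1)}$. When $q$ is prime only $\lambda=1$ is needed. The field enters the constants twice. The proof starts from the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners, and Tao \cite{GGMT,GGMT2}, whose exponent in characteristic $p$ is $O(p^3)$, and it then intersects about $2q$ dilates of the resulting subgroup.

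\begin{question}
How do the rank and the number of translates really depend on $K_1$, $K_2$, and $q$?
\end{question}

We answer this up to an absolute constant in the exponent.\footnote{All implicit constants without a subscript are absolute. Logarithms without a subscript are natural, $A$ is always finite and non-empty, and random variables take finitely many values.} We begin with prime fields.

\begin{theorem}\label{th-prime}
Let $p$ be prime and $K_1,K_2\geq2$. If $A\subset\F_p[t]$ satisfies
\[|A+A|\leq K_1|A|\quad\text{and}\quad|A+tA|\leq K_2|A|\]
then some progression $P\subseteq\langle A\rangle$ of rank at most $\log_pK_2$ is $K_1^{O(\log\min(p,K_2))}$-close to $A$.
\end{theorem}

Pl\"unnecke's inequality allows us to take $K_1=K_2^2$, which gives the following.

\begin{corollary}
If $K\geq2$ and $A\subset\F_p[t]$ satisfies $|A+tA|\leq K|A|$ then some progression of rank at most $\log_pK$ is $K^{O(\log\min(p,K))}$-close to $A$.
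\end{corollary}

Under Bloom's hypothesis for general $q$, the exponent depends on neither the size nor the characteristic of the field. This is our main result.

\begin{theorem}\label{th-gen}
Let $q$ be any prime power and $K_1,K_2\geq2$. Suppose that $A\subset\F_q[t]$ satisfies
\[|A+\lambda A|\leq K_1|A|\text{ for all }\lambda\in\F_q\quad\text{and}\quad|A+tA|\leq K_2|A|.\]
\begin{enumerate}
\item Some progression $P\subseteq\langle A\rangle$ of rank at most $\lceil\log_qK_2\rceil$ is $K_1^{409}$-close to $A$.
\item For each $0\leq\eps\leq1$, some progression $P\subseteq\langle A\rangle$ of rank at most $\log_qK_2+\eps$ is $K_1^{O(\min(1/\eps,\log q))}$-close to $A$.
\end{enumerate}
\end{theorem}

In particular, for fixed $q$ the rank is at most $\log_qK_2$ and the number of translates is $K_1^{O_q(1)}$, however large $K_2$ is. For a finite-dimensional subspace $V$ we write
\[r(V)=\dim(V+tV)-\dim V.\]
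A subspace which is a progression of rank at most $r$ has $r(V)\leq r$. Conversely, every $V$ is a progression of rank at most $r(V)$, by \cite[Theorem 3]{Bl} (see also Lemma~\ref{l-prog}).

\begin{remark}
Three examples show that these bounds are sharp.

\emph{The rank.} The subspace $A=\sum_{0\leq i<r}[n]\cdot t^{2ni}$ allows $K_1=2$ and $K_2=q^r$. Suppose that a translate of a subspace $V$ is $L$-close to $A$, with $3\log_qL<n$. Then $A\cap V$ has index at most $L$ in $A$ and at most $L^2$ in $V$. The non-zero elements of a $d$-dimensional space have exactly $d$ distinct degrees, so the degree sets of $A$ and $V$ differ in fewer than $n$ places. That of $V$ therefore has at least $r$ maximal intervals, which forces $r(V)\geq r$.

\emph{The exponent in Theorem~\ref{th-prime}.} Let $K_1=2^n$, $K_2\geq K_1^2$, and $m=\lfloor\min(p,K_2)^{1/2}\rfloor$. The set $A$ of elements of $[n]$ with coefficients in $\{0,\ldots,m-1\}$ satisfies the hypotheses. An affine space of dimension $e$ contains at most $m^e$ points of $A$. If it is $L$-close to $A$ then $L\geq m^{n-e}$ and $L\geq m^{2e-n}$, whence $L^3\geq K_1^{\log_2m}$.

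\emph{The exponent in Theorem~\ref{th-gen}(2).} Let $q=2^f$ and suppose that $j=\lfloor\eps f\rfloor+1<f$. Let $A$ consist of the elements of $[n]$ with coefficients in a fixed additive subgroup of index $2^j$. We may take $K_1=2^{jn}$ and $K_2=2^{f-j}$. Then $\log_qK_2+\eps<1$, so $P$ must be a point and $L\geq|A|=K_1^{f/j-1}$, where $f/j\geq\frac12\min(1/\eps,f)$. In particular, the ceiling in part (1) cannot be removed.
\end{remark}

The proofs use Shannon entropy $H$ and the Ruzsa distance
\[d[X;Y]=H(X'-Y')-\tfrac12H(X)-\tfrac12H(Y),\]
where $X',Y'$ are independent copies of $X,Y$. We use the basic facts in \cite[Appendix A]{GGMT} freely, including the triangle inequality and $|H(X)-H(Y)|\leq2d[X;Y]$. Inside a distance, a finite group stands for its uniform distribution. Thus
\begin{equation}\label{eq-ab}
2d[X;V]=\alpha+\beta,\quad\text{where }\alpha=H(X\bmod V)\geq0\text{ and }\beta=\log|V|-H(X)+\alpha\geq0.
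\end{equation}
For variables in an $\F_q$-vector space we put
\[D(X,Y)=\E_{\lambda\in\F_q^*}\,d[X;\lambda Y].\]
There are two ingredients. The first replaces the appeal to \cite{GGMT2}.

\begin{theorem}\label{th-space}
If $X$ takes values in a finite $\F_q$-vector space $G$ then there is an $\F_q$-subspace $V\leq G$ with $d[X;V]\leq51D(X,X)$.
\end{theorem}

The second converts a nearby subspace into one of the right rank.

\begin{theorem}\label{th-rank}
Let $X$ take values in a finite subspace $G\leq\F_q[t]$, and let $\delta=\min_{V\leq G}d[X;V]$. Suppose that $H(X+tX')\leq H(X)+R\log q$, where $X'$ is an independent copy of $X$.
\begin{enumerate}
\item For each $0<\eps\leq1$ there is $V\leq G$ with $r(V)<R+\eps$ and $d[X;V]\leq4\delta/\eps$.
\item There is $V\leq G$ with $r(V)\leq R$ and $d[X;V]\ll(\delta+1)\log q$. If $q$ is prime then the last bound can be replaced by $d[X;V]\ll\delta+(d[X;X]+1)\log q$.
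\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{th-prime} and \ref{th-gen}]
Let $X$ be uniform on $A$, let $G=\langle A\rangle$, and let $R=\log_qK_2$. We first check that any subspace $V$ is $K_1e^{2d[X;V]}$-close to $A$. In the notation of \eqref{eq-ab} we have $|V|/|A|=e^{\beta-\alpha}$, and some coset of $V$ meets $A$ in a set $B$ of size at least $e^{-\alpha}|A|=e^{-\beta}|V|$. Since $|A+B|\leq K_1|A|$, at most $K_1e^\alpha$ cosets of $V$ meet $A$. If $S'\subseteq V$ is maximal such that the sets $x+B$ with $x\in S'$ are disjoint, then $|S'|\leq e^\beta$ and $V\subseteq B-B+S'$, as required.

In Theorem~\ref{th-gen} we have $D(X,X)\leq\log K_1$, so $\delta\leq51\log K_1$ by Theorem~\ref{th-space}. Theorem~\ref{th-rank}(1) gives rank less than $R+\eps$ with $L=K_1^{1+408/\eps}$, and Theorem~\ref{th-rank}(2) gives rank at most $R$ with $L=K_1^{O(\log q)}$. Both parts follow.

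In Theorem~\ref{th-prime} we have $d[X;X]\leq2d[X;-X]\leq2\log K_1$. The inequality $d[X;aX]\ll(1+\log a)\,d[X;X]$ for positive integers $a<p$ \cite[(1.2)]{GGMT2} and Theorem~\ref{th-space} give $\delta\ll\log p\log K_1$. Theorem~\ref{th-rank}(2) now gives $L=K_1^{O(\log p)}$, which suffices if $p\leq2K_2$. If $p>2K_2$ then $|A|\leq K_1^{O(\log K_2)}$ by Theorem~\ref{th-dil} below, and we take $P=\{0\}$.
\end{proof}

Theorems~\ref{th-space} and \ref{th-rank} are proved in Sections~\ref{sec-space} and \ref{sec-rank}. Section~\ref{sec-dil} contains Theorem~\ref{th-dil}, which also settles \cite[Conjecture 1]{Bl}. We have not optimised the numerical constants.

\section{Proof of Theorem~\ref{th-space}}\label{sec-space}

Following \cite{GGMT}, we minimise a distance with a penalty term and test the minimiser against sums and fibres. The last step of \cite{GGMT,GGMT2} uses an identity that depends on the characteristic. We instead apply a random invertible matrix to $128$ independent variables and reveal the outputs one at a time. Two consecutive outputs are then nearly independent, while by symmetry all their non-trivial linear combinations have the same entropy. Revealing outputs in this way is the basic device of polar coding \cite{Ar}, where random matrices have also been used \cite{FHMV}.

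We need two results of Green, Manners, and Tao \cite[Propositions 1.3 and 1.4]{GMT}, valid in any abelian group.
\begin{itemize}
\item[(A)] There is an absolute $\eps_0>0$ such that if $d[Y;Z]\leq\eps_0$ then $d[Y;\Gamma],d[Z;\Gamma]\leq12d[Y;Z]$ for some finite subgroup $\Gamma$.
\item[(B)] For any homomorphism $\pi$ we have $d[\pi Y;\pi Z]+d[(Y\mid\pi Y);(Z\mid\pi Z)]\leq d[Y;Z]$.
\end{itemize}
Here a \emph{family} $\cY=(Y\mid W)$ is the random distribution $(Y\mid W=w)$, with $w$ drawn according to $W$. Entropies and distances of families are defined by averaging over members. In a distance or sum of two families the members are drawn independently, even when the families are the same.

Call two families \emph{equivalent} if their members can be coupled so as to differ by a translation and a non-zero dilation. The quantity $D$ is symmetric and depends only on equivalence classes. Denote the variable in Theorem~\ref{th-space} by $X_0$, and put $\rho(Y)=D(X_0,Y)$. As in \cite{GGMT}, we have
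\begin{align}
\rho(Y+Z)&\leq\rho(Y)+\tfrac12\big(H(Y+Z)-H(Y)\big)\quad\text{for independent }Y,Z,\label{eq-r1}\\
\rho(Y\mid W)&\leq\rho(Y)+\tfrac12\big(H(Y)-H(Y\mid W)\big).\label{eq-r2}
\end{align}
The first follows from the Kaimanovich--Vershik inequality $H(T+Y+Z)-H(T+Y)\leq H(Y+Z)-H(Y)$ for independent $T,Y,Z$. The second holds because conditioning does not increase entropy.

Given independent $(Y,W)$ and $(Y',W')$, with families $\cY$ and $\cY'$, take an independent uniform $\lambda\in\F_q^*$ and define
\[\cY\vee\cY'=(Y+\lambda Y'\mid\lambda,W,W'),\qquad\cY\wedge\cY'=(Y\mid Y+\lambda Y',\lambda,W,W').\]
Both operations respect equivalence and are commutative up to equivalence.

\begin{lemma}\label{l-step}
Let $\cS=\cY\vee\cY'$, $\cR=\cY\wedge\cY'$, and $u=D(\cY,\cY')$. Let $h_*$ and $\rho_*$ be the averages of $H$ and $\rho$ over the two families $\cY,\cY'$. Then
\[H(\cS)=h_*+u,\qquad H(\cR)=h_*-u,\qquad\rho(\cS),\rho(\cR)\leq\rho_*+u/2,\]
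and $D(\cS,\cS)+D(\cR,\cR)\leq2u$.
\end{lemma}
\begin{proof}
The entropies are given by the definition of $D$ and the chain rule. For the bounds on $\rho$, apply \eqref{eq-r1} or \eqref{eq-r2} starting from each of $\cY$ and $\cY'$, and average. Finally, let $Y_1,Y_2$ be members of $\cY$ and $Y_1',Y_2'$ members of $\cY'$, all independent. Apply (B), with $\pi$ the addition map, to $(Y_1,\lambda Y_1')$ and $\mu(Y_2',\lambda'Y_2)$, and average over the members and over $\lambda,\lambda',\mu\in\F_q^*$. The left side becomes $D(\cS,\cS)+D(\cR,\cR)$ and the right side becomes $2u$.
\end{proof}

The next lemma is a form of Tao's entropic Balog--Szemer\'edi--Gowers theorem \cite{Ta}, proved by the same argument with paths of length three. What matters for us is that the conditioning does not depend on the dilation.

\begin{lemma}\label{l-bsg}
Let $Y,Z$ be $G$-valued, with mutual information $I$. If $(y,z)$ is drawn according to $(Y,Z)$ then
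\[\E_{y,z}D\big((Y\mid Z=z),(Z\mid Y=y)\big)\leq3\,\E_{\mu\in\F_q^*}H(Y+\mu Z)-\tfrac32\big(H(Y)+H(Z)\big)+4I.\]
\end{lemma}
\begin{proof}
Given $(Y,Z)=(y,z)$, draw $Y'$ from $(Y\mid Z=z)$ and $Z'$ from $(Z\mid Y=y)$ independently. Both $(Y',Z)$ and $(Y,Z')$ are distributed as $(Y,Z)$. With $\Sigma=H(Y)+H(Z)$ we have $H(Y,Z,Y',Z')=2\Sigma-3I$.

The variable $Y'+\mu Z'$ is determined by the pair $(Y',Z')$, and also by the triple $(Y'+\mu Z,\,Y+\mu Z,\,Y+\mu Z')$. The pair and triple together determine all four variables. Submodularity gives
\[H(Y'+\mu Z')+2\Sigma-3I\leq\Sigma+3H(Y+\mu Z).\]
The lemma follows, since its left side is $\E_\mu H(Y'+\mu Z'\mid Y,Z)-\Sigma/2+I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-space}]
Let $\eta=1/100$. By compactness there is a pair $X,X'$ of distributions on $G$ minimising $D(X,X')+\eta(\rho(X)+\rho(X'))$. Let $k=D(X,X')$, and let $h$ and $\bar\rho$ be the averages of $H$ and $\rho$ over this pair. For all distributions $Y,Y'$, and hence for all families,
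\begin{equation}\label{eq-min}
D(Y,Y')\geq k-\eta\big(\rho(Y)+\rho(Y')-2\bar\rho\big).
\end{equation}
We will show that $k=0$.

\emph{Iterated sums and fibres.} Put $\cS_1=X\vee X'$ and $\cS_{j+1}=\cS_j\vee\cS_j$, and define $\cR_j$ likewise using $\wedge$. Write $H(\cS_j)=h+a_j$, $a_0=0$, and $u_j=a_j-a_{j-1}$. By Lemma~\ref{l-step}, $u_1=k$ and $u_{j+1}=D(\cS_j,\cS_j)$.

Let $\cS_j^-$ be the result of applying $\wedge$ to the pair from which $\cS_j$ was formed. By Lemma~\ref{l-step} and induction, $\rho(\cS_j)$ and $\rho(\cS_j^-)$ are at most $\bar\rho+a_j/2$. Thus $D(\cS_j^-,\cS_j^-)\geq k-\eta a_j$ by \eqref{eq-min}, and Lemma~\ref{l-step} gives
\[u_{j+1}\leq2u_j-k+\eta(u_1+\cdots+u_j).\]
It follows in turn that $u_1,\ldots,u_7$ are at most $k$ times
\[1,\quad1.01,\quad1.05,\quad1.14,\quad1.33,\quad1.72,\quad2.52.\]
These numbers sum to less than $10$. The same argument applies with $\vee$ and $\wedge$ exchanged, and so
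\begin{equation}\label{eq-ten}
H(\cS_7)\leq h+10k\quad\text{and}\quad H(\cR_7)\geq h-10k.
\end{equation}
Let $n=2^7$, let $X_1,\ldots,X_n$ be independent copies of $X$ and $X'$ alternately, and let $\Lambda=(\lambda_i)$ be independent of them and uniform in $(\F_q^*)^n$. Unwinding the definitions, $\cS_7$ and $\cR_7$ are equivalent to
\[\Big(\sum_i\lambda_iX_i\;\Big|\;\Lambda\Big)\quad\text{and}\quad\big(\lambda_1X_1\mid\Lambda,(\lambda_iX_i-\lambda_{i'}X_{i'})_{i,i'\leq n}\big)\]
respectively. In the second family $\lambda_1X_1$ can be replaced by any $\lambda_iX_i$.

\emph{A random change of basis.} Let $M$ be uniform in $\mathrm{GL}_n(\F_q)$ and independent of the $X_i$, and put
\[T_j=\sum_iM_{ji}X_i,\qquad W_j=(M,T_1,\ldots,T_{j-1}),\qquad g_j=H(T_j\mid W_j).\]
Row operations preserve the distribution of $M$. Hence, for $j<n$ and all $\mu\in\F_q$,
\begin{equation}\label{eq-sym}
H(T_{j+1}\mid W_j)=H(T_j+\mu T_{j+1}\mid W_j)=g_j,\qquad I(T_j:T_{j+1}\mid W_j)=g_j-g_{j+1}.
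\end{equation}
In particular $g_1\geq\cdots\geq g_n$.

The first row of $M$ is a uniform non-zero vector. Given its support, its non-zero entries are independent and uniform in $\F_q^*$. Adding further independent summands cannot decrease entropy, so $g_1\leq H(\cS_7)$.

Similarly, the last column $v$ of $M^{-1}$ is a uniform non-zero vector, and the first $n-1$ rows of $M$ span $v^\perp$. Let $J$ be the support of $v$, let $i_0=\min J$, and put $\lambda_i=v_i^{-1}$ for $i\in J$. Given $M$, knowing $T_1,\ldots,T_{n-1}$ is the same as knowing the $X_i$ with $i\notin J$ and the differences $\lambda_iX_i-\lambda_{i'}X_{i'}$ with $i,i'\in J$. Once these are known, $T_n$ and $\lambda_{i_0}X_{i_0}$ determine each other. By independence we may drop the $X_i$ with $i\notin J$ from the conditioning. Choosing the remaining $\lambda_i$ at random and conditioning on all the differences can then only decrease entropy, so $g_n\geq H(\cR_7)$.

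By \eqref{eq-ten}, all the $g_j$ lie in $[h-10k,h+10k]$. We can therefore fix $j<n$ with $g_j-g_{j+1}\leq20k/127$.

\emph{A better pair.} Draw $(w,y,z)$ according to $(W_j,T_j,T_{j+1})$ and set
\[Y=(T_j\mid W_j=w,\,T_{j+1}=z),\qquad Y'=(T_{j+1}\mid W_j=w,\,T_j=y).\]
Applying Lemma~\ref{l-bsg} for each $w$ and using \eqref{eq-sym}, we obtain $\E D(Y,Y')\leq80k/127$.

To bound the penalty, apply \eqref{eq-r1} to $T_j$ for fixed $M$, starting from the summand $M_{ji}X_i$ with $i$ chosen uniformly from the support of the $j$th row. After averaging over $M$ this index is uniform in $\{1,\ldots,n\}$, so $\rho(T_j\mid M)\leq\bar\rho+(g_1-h)/2$. By \eqref{eq-r2},
\[\E\rho(Y)\leq\bar\rho+\tfrac12(g_1-h)+\tfrac12(g_1-g_{j+1})\leq\bar\rho+15k,\]
and by symmetry the same holds for $Y'$. Averaging \eqref{eq-min} gives $80k/127\geq k-30\eta k=7k/10$. Hence $k=0$.

Thus $d[X;\lambda X']=0$ for all $\lambda\in\F_q^*$. By (A) there is a subgroup $V$ with $d[X;V]=d[X';V]=0$. The triangle inequality gives $d[V;\lambda V]=0$, so $V$ is a subspace, and it also gives $\rho(X)=\rho(X')=d[X_0;V]$. Comparing the minimiser with the pair $X_0,X_0$, we conclude that $2\eta\,d[X_0;V]\leq(1+2\eta)D(X_0,X_0)$.
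\end{proof}

\section{Proof of Theorem~\ref{th-rank}}\label{sec-rank}

We use Kronecker's classification, which holds over any field $F$ (see \cite{Di} or \cite[Section 4.3]{Be}). It says that a pair of linear maps $a,b:Q\to Q'$ between finite-dimensional spaces is a direct sum of \emph{blocks} $a_i,b_i:Q_i\to Q_i'$ of the following types.
\begin{itemize}
\item Type $0$: one of $a_i,b_i$ is an isomorphism.
\item Type $+$: $Q_i=F^n$ and $Q_i'=F^{n+1}$, with $a_i(x)=(x,0)$ and $b_i(x)=(0,x)$.
\item Type $-$: $Q_i=F^n$ and $Q_i'=F^{n-1}$, where $a_i$ deletes the first coordinate and $b_i$ the last.
\end{itemize}
We call $\dim Q_i$ the \emph{length} of the block. If $V\leq W$ are finite-dimensional subspaces of a torsion-free $F[t]$-module, the \emph{blocks of $W/V$} are those of the maps $W/V\to(W+tW)/(V+tV)$ induced by $x\mapsto x$ and $x\mapsto tx$.

The first lemma is Bloom's structure theorem for subspaces. The proof we give was suggested by Sawin \cite[Remark 1]{Bl}.

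\begin{lemma}\label{l-prog}
The space $V=V/\{0\}$ has exactly $r(V)$ blocks, all of type $+$ and positive length. Hence it is a direct sum of $r(V)$ spaces of the form $[n]\cdot x$.
\end{lemma}
\begin{proof}
Type $-$ is excluded because both maps are injective. A non-zero block of type $0$ would have $tQ_i=Q_i$, and would be torsion by the Cayley--Hamilton theorem. Length zero is excluded because the two images span $V+tV$. Comparing dimensions gives the number of blocks.
\end{proof}

The classification also lets us interpolate between nested subspaces. For such subspaces $d[V_1;V_2]=\frac12|\dim V_1-\dim V_2|\log q$.

\begin{lemma}\label{l-interp}
Suppose that one of $V_1,V_2\leq G$ contains the other, and that $m$ is an integer with $r(V_1)\leq m<r(V_2)$. Then there is a subspace $V$ between them with $r(V)\leq m$ and
\[d[V;V_2]\leq\frac{r(V_2)-m}{r(V_2)-r(V_1)}\,d[V_1;V_2].\]
\end{lemma}
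\begin{proof}
If $U\leq W$ and $V/U$ is a sum of some blocks of $W/U$, then
\begin{equation}\label{eq-blocks}
r(V)\leq r(U)+\#\{\text{chosen blocks of type }+\}-\#\{\text{chosen blocks of type }-\},
\end{equation}
with equality when all blocks are chosen. If $V_2\leq V_1$, it follows that $V_1/V_2$ has at least $r(V_2)-r(V_1)$ blocks of type $-$, and we adjoin the shortest $r(V_2)-m$ of these to $V_2$. If $V_1\leq V_2$, then $V_2/V_1$ has at least $r(V_2)-r(V_1)$ blocks of type $+$, and we omit the shortest $r(V_2)-m$ of these.
\end{proof}

Next we replace $X$ by a chain of subspaces whose average rank is at most $R$. The chain is the Harder--Narasimhan filtration of a submodular function (see for example \cite[Section 1.3]{BS}), and the comparison of minimisers is the standard argument of Topkis \cite{To}.

\begin{lemma}\label{l-chain}
There are subspaces $V_s\leq G$, decreasing with $s\in(0,1]$, such that
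\[\int_0^1r(V_s)\,ds\leq R\quad\text{and}\quad\int_0^1d[X;V_s]\,ds\leq2\delta.\]
\end{lemma}
\begin{proof}
For a variable $Y$ in $\F_q[t]$ and a finite subspace $V$, let
\[f_{Y,s}(V)=H(Y\bmod V)+s\log|V|.\]
Intersecting $V$ with the span of the support of $Y$ does not change the first term, so minimisers exist and lie in this span. Submodularity of entropy shows that $f=f_{Y,s}$ satisfies $f(V+W)+f(V\cap W)\leq f(V)+f(W)$. A sum of minimisers is therefore a minimiser. Let $V_s(Y)$ be the largest one, and put $V_s=V_s(X)$.

Suppose that $f,f'$ are two such functions and that $f'-f$ is non-increasing under inclusion. Their largest minimisers $V,V'$ satisfy
\[f'(V+V')-f'(V')\leq f'(V)-f'(V\cap V')\leq f(V)-f(V\cap V')\leq0,\]
so $V\leq V'$. This shows that $V_s(Y)$ decreases with $s$. It also shows that $V_s(Y)\leq V_s(Y+Z)$ for independent $Y,Z$, because for $V\leq W$ conditioning on $Z$ gives
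\[H\big((Y+Z)\bmod V\mid(Y+Z)\bmod W\big)\geq H(Y\bmod V\mid Y\bmod W).\]
Since $V_s(tX')=tV_s$, we deduce that $V_s+tV_s\leq V_s(X+tX')$.

The function $\Phi_Y(s)=\min_Vf_{Y,s}(V)$ is concave and piecewise linear, with slope $\log|V_s(Y)|$. Also $\Phi_Y(0+)=0$ and $\Phi_Y(1)=H(Y)$. Hence $\int_0^1\log|V_s(Y)|\,ds=H(Y)$, and so
\[\log q\int_0^1r(V_s)\,ds\leq H(X+tX')-H(X)\leq R\log q.\]
Finally, write $\Phi=\Phi_X$. By \eqref{eq-ab} we have $d[X;V]=f_{X,1/2}(V)-H(X)/2$, so $\delta=\Phi(1/2)-H(X)/2$. Integration by parts and concavity give
\[\int_0^1d[X;V_s]\,ds=\int_0^1H(X\bmod V_s)\,ds=\int_0^1(\Phi-s\Phi')\,ds=2\int_0^1\Phi\,ds-H(X)\leq2\delta.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-rank}(1)]
The mean of the points $(r(V_s),d[X;V_s])$ lies in their convex hull, which is a polygon. Moving down to its boundary, we find two members of the chain, with ranks $r_1\leq r_2$ and distances $d_1,d_2$ from $X$, and some $\theta\in[0,1]$ such that
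\[\theta r_1+(1-\theta)r_2\leq R\quad\text{and}\quad\theta d_1+(1-\theta)d_2\leq2\delta.\]
Let $m$ be the largest integer less than $R+\eps$, so that $r_1\leq m$. If $r_2\leq m$ then the nearer of the two subspaces suffices. Otherwise
\[\theta(r_2-r_1)\geq r_2-R\geq r_2-m-1+\eps\geq\eps(r_2-m).\]
With $\sigma=\min(1,\theta/\eps)$, Lemma~\ref{l-interp} gives $V$ with $r(V)\leq m$ and $d[X;V]\leq d_2+\sigma(d_1+d_2)$. Therefore
\[\min(d_1,d[X;V])\leq\sigma d_1+(1-\sigma)d[X;V]\leq2\sigma d_1+2(1-\sigma)d_2\leq4\delta/\eps,\]
and either $V$ or the subspace of rank $r_1$ is as required.
\end{proof}

To remove the last unit of rank we need to know that addition is efficient for nearly uniform and for nearly constant variables. The next lemma is related to the `suction at the ends' estimates for polar codes \cite{BGNRS}. Its constant does not depend on $q$.

\begin{lemma}\label{l-ends}
There is an absolute $0<c\leq1/8$ such that the following holds for families $\cY_j$ on $\F_q$, where $h_j=H(\cY_j)$ and $s_j=H(\cY_{j-1}+\cY_j)$.
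\begin{enumerate}
\item If $h_1,h_2,h_3\geq\log q-c$ then $s_2+s_3\geq h_2+\log q$.
\item If $h_1,\ldots,h_4\leq c$ then $s_2+s_3+s_4\geq h_1+h_2+h_3+h_4$.
\end{enumerate}
\end{lemma}
\begin{proof}
Throughout, $Y$ and $Z$ are independent.

(1) Let $e(Y)=\log q-H(Y)$, the relative entropy of $Y$ from the uniform distribution. By Pinsker's inequality, any two translates of $Y$ are within $\sqrt{2e(Y)}$ in total variation. A stochastic matrix whose rows are pairwise within $\kappa$ in total variation multiplies relative entropy by at most $\kappa$ \cite{CI}. Hence $e(Y+Z)\leq\sqrt{2e(Y)}\,e(Z)$. Averaging and using Jensen's inequality, both $e(\cY_1+\cY_2)$ and $e(\cY_2+\cY_3)$ are at most $e(\cY_2)/2$. This is the claim.

(2) Translate every distribution so that $0$ is a most likely value. Let $\gamma>0$ be a small absolute constant, and put $\theta_Y=\mathbb P(Y\neq0)$ and $\psi_Y=\min(\theta_Y,\gamma)$. Note that $\theta_Y\leq H(Y)$.

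For each $x$, the function $\nu_x(y)=\frac12(1_{y=x}+\mathbb P(Y=y))$ is a probability distribution, so $H(Y\mid Y+Z)\leq-\E\log\nu_{Y+Z}(Y)$. The events $\{Y=Z=0\}$, $\{Y\neq0,Z=0\}$, and $\{Z\neq0\}$ contribute at most $\theta_Y$, $\theta_Y\log2$, and $\theta_Z(\log2+H(Y))$ to this expectation. Consequently
\begin{equation}\label{eq-low1}
H(Y)+H(Z)-H(Y+Z)=H(Y\mid Y+Z)\leq2(\psi_Y+\psi_Z)+\frac{\psi_YH(Z)+\psi_ZH(Y)}{\gamma}
\end{equation}
if $\theta_Y,\theta_Z\leq\gamma$. In the other cases \eqref{eq-low1} follows from $H(Y\mid Y+Z)\leq\min(H(Y),H(Z))$.

We also claim that
\begin{equation}\label{eq-low2}
H(Y+Z)-H(Y)\geq6\psi_Z\quad\text{if }\theta_Y\leq\gamma.
\end{equation}
The left side is the average, over values $z$ of $Z$, of the relative entropy of $Y+z$ from $Y+Z$. For $z\neq0$ the point $z$ has probability at least $1-\gamma$ under the first distribution and at most $\min(\theta_Z,\frac12)+\gamma$ under the second. The relative entropy is therefore at least
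\[(1-\gamma)\log\frac1{\min(\theta_Z,\frac12)+\gamma}-\gamma\log\frac1\gamma-(1-\gamma)\log\frac1{1-\gamma}.\]
For small enough $\gamma$ this is always at least $1/2$, and is at least $6$ when $\theta_Z\leq12\gamma$. Multiplying by $\theta_Z$ proves \eqref{eq-low2}.

Take $c=\gamma/2$, and let $\psi_j$ be the mean of $\psi$ over $\cY_j$. By Markov's inequality, a member of $\cY_1$ or $\cY_4$ has $\theta\leq\gamma$ with probability at least $1/2$. The left side of \eqref{eq-low2} is never negative, so averaging \eqref{eq-low2} and \eqref{eq-low1} gives
\[s_2\geq h_1+3\psi_2,\qquad s_4\geq h_4+3\psi_3,\qquad s_3\geq h_2+h_3-\tfrac52(\psi_2+\psi_3).\]
Adding these completes the proof.
\end{proof}

We now split the entropy growth among the blocks. This discussion applies to any variable $X$ in a finite-dimensional subspace $G$ of a torsion-free $F[t]$-module. Fix $V\leq G$, and list the blocks of $G/V$ followed by those of $V$. Choosing lifts, we have $G=\bigoplus Q_i$ and $G+tG=\bigoplus Q_i'$. Let $X^{(i)}$ be the components of $X$. The $i$th component of $X+tX'$ is $a_iX^{(i)}+b_iX'^{(i)}$ plus a function of the earlier components of $X$ and $X'$. By the chain rule,
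\begin{equation}\label{eq-E}
H(X+tX')-H(X)\geq\sum_iE_i,
\end{equation}
where
\[E_i=H\big(a_iX^{(i)}+b_iX'^{(i)}\mid X^{(<i)},X'^{(<i)}\big)-H\big(X^{(i)}\mid X^{(<i)}\big).\]
For types $0$ and $+$ one of the maps is injective, so $E_i\geq0$.

Use the standard basis in blocks of type $\pm$ and any basis in the others. To each coordinate of $X$ attach the family obtained by conditioning it on all earlier coordinates. Consider a block of type $\pm$ and length $n\geq1$, with families $\cY_1,\ldots,\cY_n$, and define $h_j,s_j$ as in Lemma~\ref{l-ends}. For type $+$ we have $a_ix+b_ix'=(x_1,x_2+x_1',\ldots,x_n+x_{n-1}',x_n')$, and for type $-$ the first and last entries are absent. The entries before $x_j+x_{j-1}'$ are determined by $x_{<j}$ and $x'_{<j-1}$. Another use of the chain rule gives
\begin{equation}\label{eq-block}
E_i\geq\sum_{j=2}^ns_j-\sum_{j=1}^nh_j+\begin{cases}h_1+h_n&\text{for type }+,\\0&\text{for type }-,\end{cases}
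\end{equation}
and here $s_j\geq\max(h_{j-1},h_j)$.

\begin{lemma}\label{l-coord}
Let $\cY_j$ run over the families attached to all the coordinates of $X$, and let $\delta_j=d[\cY_j;\cY_j]$. Then $\sum\delta_j\leq d[X;X]$. If $\delta_j\leq c':=\min(\eps_0,c/26)$ then $\big|H(\cY_j)-\log|\Gamma|\big|\leq26\delta_j\leq c$ for some finite additive subgroup $\Gamma$ of $F$.
\end{lemma}
\begin{proof}
The first claim follows by iterating (B). For the second, choose a member $Y$ of $\cY_j$ with $d[Y;\cY_j]\leq\delta_j$, and then a member $Z$ with $d[Y;Z]\leq\delta_j$. By (A) there is $\Gamma$ with $d[Y;\Gamma]\leq12\delta_j$, and hence $d[\cY_j;\Gamma]\leq13\delta_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-rank}(2)]
By part (1) there is $V$ with $r(V)<R+1$ and $d[X;V]\leq4\delta$. We may assume that $r(V)>R$. Define the \emph{error} of a coordinate with family $\cY$ to be $H(\cY)$ in a block of $G/V$, and $\log q-H(\cY)$ in a block of $V$. By the chain rule and \eqref{eq-ab}, the errors sum to $\alpha+\beta\leq8\delta$.

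Call a coordinate \emph{good} if its error is at most $c$, and let $B$ be the number of other coordinates. Then $B\leq8\delta/c$. If $q$ is prime, Lemma~\ref{l-coord} shows that a coordinate which is not good either has $\delta_j>c'$ or has error at least $\log q-c\geq\frac12\log q$. In this case $B\ll d[X;X]+\delta/\log q$.

Suppose that a block contains a run of consecutive good coordinates. In \eqref{eq-block} we bound the terms $s_j$ within the run by Lemma~\ref{l-ends}. For a block of $V$ and a run of three, we use $s_j\geq h_j$ for the earlier terms and $s_j\geq h_{j-1}$ for the later terms, and obtain $E_i\geq\log q$. For a block of $G/V$ of type $-$ and a run of four, we use $s_j\geq h_{j-1}$ for the earlier terms and $s_j\geq h_j$ for the later terms, and obtain $E_i\geq0$.

By \eqref{eq-E} we have $\sum E_i<r(V)\log q$. Hence some block of $V$, or some block of $G/V$ of type $-$, has no four consecutive good coordinates. Its length is at most $4B+3$. Omit it from $V$ in the first case, and adjoin it to $V$ in the second. By \eqref{eq-blocks} the resulting space $V^*$ has $r(V^*)\leq r(V)-1<R$, and
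\[d[X;V^*]\leq4\delta+\tfrac12(4B+3)\log q.\]
The two bounds for $B$ give the two claims.
\end{proof}

\section{Transcendental dilates}\label{sec-dil}

Let $A\subset\mathbb R$ and let $\xi$ be transcendental. Following work of Konyagin and {\L}aba and of Sanders, Conlon and Lim \cite{CL} proved that $|A+\xi A|\leq K|A|$ implies $\log|A|\ll(\log K)^2$. Bloom \cite[Conjecture 1]{Bl} conjectured that one factor of $\log K$ can be replaced by the logarithm of the ordinary doubling constant. This is the case $F=\mathbb Q$ of the next theorem, with $t$ acting on $\mathbb R$ as multiplication by $\xi$. The case $F=\F_p$ completes the proof of Theorem~\ref{th-prime}. Our use of (A) one coordinate at a time is modelled on the treatment of skew dimension in \cite{GMT}.

\begin{theorem}\label{th-dil}
Let $K_1,K_2\geq2$, and let $F$ be either $\mathbb Q$ or $\F_p$ with $p>2K_2$. If $A$ is a finite subset of a torsion-free $F[t]$-module with $|A+A|\leq K_1|A|$ and $|A+tA|\leq K_2|A|$, then
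\[\log|A|\ll(\log K_1)(\log K_2).\]
\end{theorem}
\begin{proof}
Let $X$ be uniform on $A$, and take $V=G$ to be the $F$-span of $A$. All blocks have type $+$ by Lemma~\ref{l-prog}. Fix a position $m$ in a block. Using $s_j\geq h_j$ for $j\leq m$ and $s_j\geq h_{j-1}$ for $j>m$ in \eqref{eq-block} gives $E_i\geq h_m$. By \eqref{eq-E}, every coordinate family therefore has $H(\cY_j)\leq\log K_2$.

If $\delta_j\leq c'$ then the group $\Gamma$ in Lemma~\ref{l-coord} is trivial, since otherwise $F=\F_p$ and $H(\cY_j)\geq\log p-c>\log K_2$. In this case $H(\cY_j)\leq26\delta_j$. If $\delta_j>c'$ then $H(\cY_j)\leq\delta_j(\log K_2)/c'$. Summing over the coordinates,
\[\log|A|=\sum_jH(\cY_j)\ll d[X;X]\log K_2\leq2(\log K_1)(\log K_2).\qedhere\]
\end{proof}

\end{document}
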